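# Two-dimensional superintegrable systems of arbitrary degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study surfaces whose geodesic flow has three independent integrals polynomial in the momenta, with no restriction on their degrees. Every such smooth metric is analytic and algebraic in suitable coordinates. All of them come from one construction on rational Poisson surfaces, and their Poisson fields have three types of normal form. We deduce the sharp bound for the number of Killing tensors of each degree, and the algebraicity of superintegrable potentials in constant curvature. We also construct real-analytic metrics on the sphere whose lowest nontrivial integral has any prescribed odd degree $k\ge3$.

## 1. Introduction

Let $g$ be a smooth Riemannian or Lorentzian metric on a connected surface, and let $H=|p|^2$. A *Killing tensor* of degree $d$ is an integral of $H$ that is a homogeneous polynomial of degree $d$ in the momenta. These form a space $\mathcal K_d$. The metric is *superintegrable* if it has Killing tensors $A,B$ with $H,A,B$ functionally independent, or equivalently with $\{A,B\}\not\equiv0$. For $H=|p|^2+U$ one allows inhomogeneous polynomials.

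### Previous results

Koenigs [Koe] classified the metrics with quadratic $A,B$. Kalnins–Kress–Miller [KKM] and Daskaloyannis–Ypsilantis [DY] included potentials. The classification in [DY] rests on the fact that $\{A,B\}^2$ is then a cubic polynomial in $H,A,B$.

In higher degree, the known classifications assume a Killing vector [MS, No, Va, DMPS] or a fixed background metric, usually with separation of variables [MPW]. In general, Matveev [Ma] proved that $\{A,B\}$ is algebraic over $H,A,B$. He conjectured that superintegrable Riemannian metrics are analytic off a discrete set, and proved a special case in which the curvature is constant on an open set.

Kruglikov [Kr] conjectured that $\dim\mathcal K_3\le4$ unless the curvature is constant. This was proved in [MS] for metrics with a Killing vector.

Bolsinov–Kozlov–Fomenko [BKF] asked whether the lowest degree of a nontrivial integral on $S^2$ can exceed four; see also [BMMT, §3]. Matveev [Ma] showed that it can, using Kiyohara's metrics [Ki]. Those metrics are round on an open set, and are neither analytic nor superintegrable. I know of no earlier analytic example, and of no earlier superintegrable metric on $S^2$ without a Killing vector.

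### New results

A *Nash function* is a real-analytic algebraic function.

**Theorem A.** *Near every point, a smooth superintegrable metric has Nash coefficients in suitable coordinates. In particular, a superintegrable Riemannian metric and its Killing tensors are analytic in isothermal coordinates.*

This proves Matveev's conjecture, with no exceptional set. It also reduces the classification to holomorphic metrics. For these we allow integrals rational in the momenta as well.

A *Poisson triple* $(Z,\omega,\sigma)$ consists of a smooth complex projective rational surface $Z$, a rational 2-form $\omega$ without zeros, and an involution $\sigma$ with $\sigma^*\omega=-\omega$. Let $N$ be the polar divisor of $\omega$. An immersion $c:\mathbb P^1\to Z$ is *admissible* if
$$c(-t)=\sigma(c(t)),\qquad c^*N=2[0]+2[\infty],$$
and $c(0),c(\infty)$ lie on multiple components of $N$.

**Theorem B (classification).**

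1. *Up to scaling of $t$, the admissible curves near a given one form a smooth surface $M$. The evaluation map $\Phi:M\times\mathbb P^1\to Z$ satisfies $\Phi^*\omega=d(t\alpha+t^{-1}\beta)$ for a coframe $\alpha,\beta$ on $M$. Every rational function on $Z$ is a rational integral of the metric $g=4\alpha\beta$.*
2. *Every rationally superintegrable holomorphic germ arises in this way off a proper analytic subset, with $\mathbb C(Z)$ the field of all its rational integrals on $\{H=1\}$. One can choose $Z$ so that $H^0(Z,dN)=\mathcal K_{2d}\oplus\mathcal K_{2d-1}$ for all $d\ge1$. The metric is then polynomially superintegrable exactly when $N$ is big. In that case its algebra of Killing tensors is finitely generated.*
3. *If the triple has an admissible curve, then $\mathbb C(Z)=\mathbb C(A,B,C)$, where $A,B$ are $\sigma$-invariant, $C=\{A,B\}=dA\wedge dB/\omega$, and one of the following holds with polynomials $p,q$:*
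$$\begin{aligned}
&(\mathsf A)\quad C^2=A^2+p(B),\\
&(\mathsf D)\quad C^2=B\,(A^2+p(B)),\\
&(\mathsf E)\quad C^2=A^3+p(B)A+q(B),\qquad \deg p\le3,\ \deg q\le5 .
\end{aligned}$$

The metric is read off from the family of curves by the formula
$$(\partial_tA\,dB-\partial_tB\,dA)/C=\alpha-t^{-2}\beta .$$
Thus no differential equation remains to be solved. We do not enumerate the isometry classes degree by degree, or their real forms.

**Theorem C.** *If a smooth metric on a connected surface has nonconstant curvature, then*
$$\dim\mathcal K_d\le(\lfloor d/2\rfloor+1)^2\qquad(d\ge2).$$
*The bound is sharp for every $d$.*

The case $d=3$ is the bound conjectured by Kruglikov.

**Theorem D.** *For every odd $k\ge3$ there are real-analytic metrics on $S^2$, arbitrarily close to the round one, with the following properties. All geodesics are closed. The metric is superintegrable, with integrals of degrees $k,\,2k-1,\,2k-1$. Every polynomial integral of degree less than $k$ is a polynomial in $H$.*

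**Theorem E.** *If $|p|^2+U$ is a smooth superintegrable Hamiltonian on a Riemannian surface, then $g$ and $U$ are analytic in isothermal coordinates. If $g=(dx^2+dy^2)/(1+\kappa(x^2+y^2))^2$ with $\kappa$ constant, then $U$ is an algebraic function of $x,y$.*

### Background

Viewing points as rational curves in a space of geodesics is the twistor idea [Hi]. Section 6 adapts the holomorphic discs of LeBrun–Mason [LM]. Determining a 2-form from its poles is familiar from Krichever's work on Whitham hierarchies [Kri]. Lemma 1 is Siegel's counting argument; for related results see [Kr2, Lv, Ma].

We use the standard fact that Killing tensors are the parallel sections of a linear connection on a prolongation bundle. Hence a nonzero Killing tensor is nowhere flat, where *flat* means vanishing to infinite order. Killing tensors of an analytic metric are analytic, and meromorphic ones are holomorphic.

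## 2. The field of integrals

Let $\mathcal O$ be the ring of formal, or of convergent, complex power series in $x_1,x_2$. Write a metric over $\mathcal O$ as $g=4\alpha\beta$, with $\alpha=dx_1$ and $\beta=dx_2$ at the origin. The unit covectors are $\theta=t\alpha+t^{-1}\beta$. Put
$$\Omega=d\theta=dt\wedge(\alpha-t^{-2}\beta)+t\,d\alpha+t^{-1}d\beta. \tag{1}$$
The geodesic field $X$ is defined by $i_X\Omega=0$ and $\theta(X)=1$. The field of *rational integrals* is
$$K=\{f\in\operatorname{Frac}(\mathcal O)(t):Xf=0\}.$$
Its Poisson bracket is given by $df\wedge dh=\{f,h\}\Omega$. Time reversal $\sigma:t\mapsto-t$ preserves $K$. The space $\mathcal K_d$ consists of the Laurent polynomials in $K$ of parity $(-1)^d$ with exponents in $[-d,d]$.

In this section $g$ is *rationally superintegrable*: there are $A,B\in K$ with $\{A,B\}\ne0$.

**Lemma 1.** *$K$ is a finite extension of $\mathbb C(A,B)$.*

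*Proof.* Fix $0\ne Q\in\mathcal O[t^{\pm1}]$. Consider the space of $P\in\mathcal O[t^{\pm1}]$ with exponents in $[-n,n]$ and $P/Q\in K$. Let $P_*,Q_*$ be the parts of lowest degree in $x$. Then $P_*/Q_*$ is killed by $t^{-1}\partial_1+t\partial_2$. So it is a power of $\ell=tx_1-t^{-1}x_2$ times a function of $t$.

Remove from $Q_*$ all factors $\ell$ and all factors depending only on $t$, and call the result $Q^\circ$. Then $P_*=Q^\circ\ell^jr(t)$ with $0\le j\le n$ and $r$ a Laurent polynomial. For each $j$, the possible $r$ lie in a space of dimension at most $2n+1$. So the space of $P$ has dimension at most $(n+1)(2n+1)$, whatever $Q$ is.

Let $e_1,\dots,e_s\in K$ be linearly independent over $\mathbb C(A,B)$. The $sm^2$ products $A^iB^je_l$ with $0\le i,j<m$ are linearly independent over $\mathbb C$. Over a common denominator they have $n\le am+b$, where $a$ depends only on $A,B$. Letting $m\to\infty$ gives $s\le2a^2$. ∎

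Thus $K$ is the function field of an algebraic surface. The form $\omega=dA\wedge dB/\{A,B\}$ is the unique rational 2-form on it that pulls back to $\Omega$. In particular $\sigma^*\omega=-\omega$.

Let $L$ be the algebraic closure of $\operatorname{Frac}\mathcal O$. The derivations $\partial_1,\partial_2$ extend to $L$, and their common kernel is $\mathbb C$. A *place* is a point $\mathfrak p\in\mathbb P^1(L)$, with local parameter $\tau=t-t_0$ or $\tau=1/t$. The order of a form at $\mathfrak p$ is the least order of its coefficients with respect to $dx_1,dx_2,d\tau$. By (1), $\Omega$ has order $-2$ at $0,\infty$ and order $0$ at every other place.

The next lemma is the key to Theorems A, B, C and E.

**Lemma 2.** *Either $\operatorname{ord}_{\mathfrak p}$ is trivial on $K$, or it restricts to $\operatorname{ord}_E$ for a curve $E$ on a smooth projective model of $K$. In the second case $\operatorname{ord}_E\omega=\operatorname{ord}_{\mathfrak p}\Omega$. The second case holds at $0$ and $\infty$.*

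*Proof.* If the restriction is trivial, then $\Omega=dA\wedge dB/\{A,B\}$ is regular at $\mathfrak p$, so $\mathfrak p\ne0,\infty$.

Otherwise let $\pi\in K$ be a uniformizer of the restriction. If its residue field were $\mathbb C$, then $A,B$ would be Laurent series in $\pi$ with constant coefficients. Our derivations are $\tau$-adically continuous, so this would give $dA\wedge dB=0$. Hence the residue field has transcendence degree one. By Zariski's lemma [KM, Lemma 2.45], repeatedly blowing up the centre of the valuation on any model turns that centre into a curve $E$.

Choose $y\in K$ regular and nonconstant along $E$. Then
$$\omega=u\,\pi^k\,d\pi\wedge dy \tag{2}$$
with $u$ a unit and $k=\operatorname{ord}_E\omega$. Write $\pi=a\tau^e+\cdots$ and $y=y_0+O(\tau)$, with $a\ne0$ and $y_0\in L\setminus\mathbb C$. Then
$$d\pi\wedge dy=ea\,\tau^{e-1}d\tau\wedge dy_0+O(\tau^e),\qquad dy_0\ne0.$$
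Therefore $e(k+1)=\operatorname{ord}_{\mathfrak p}\Omega+1=\pm1$. This forces $e=1$ and $k=\operatorname{ord}_{\mathfrak p}\Omega$. ∎

Now let $\delta$ be *any* derivation of the field $L$ over $\mathbb C$, not necessarily a combination of $\partial_1,\partial_2$. Extend it by $\delta t=0$, and put
$$\omega(\partial_t,\delta)=(\partial_tA\,\delta B-\partial_tB\,\delta A)/\{A,B\}.$$
This does not depend on the choice of $A,B$.

**Lemma 3.** *We have $\omega(\partial_t,\delta)=a-bt^{-2}$ with $a,b\in L$. Let $\xi\in L\partial_1+L\partial_2$ satisfy $\alpha(\xi)=a$ and $\beta(\xi)=b$. Then $\delta=\xi+c\,t\partial_t$ on $K$ for some $c\in L$.*

*Proof.* At each place write $\omega$ as in (2). At places that are trivial on $K$, take $\pi=A$, $y=B$ and $k=0$. Both $\delta$ and $\partial_\tau$ preserve the local ring. So the 1-form $\omega(\partial_t,\delta)\,dt$ has at most double poles at $0,\infty$ and no other poles. It is odd under $\sigma$, which gives the first claim.

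By (1), $\omega(\partial_t,\delta-\xi)=0$. Hence $\delta-\xi$ agrees on $K$ with a rational vector field $\rho(t)\partial_t$. At each place one of $\partial_\tau\pi,\partial_\tau y$ is a unit. In the divisorial case this holds because $e=1$, and in the trivial case because $i_{\partial_\tau}\Omega$ does not vanish. So $\rho\,\partial_t$ is regular on $\mathbb P^1$. It vanishes at $0$ and $\infty$, because $(\delta-\xi)\pi$ does. ∎

**Proposition 4.** *Suppose $A,B$ are Laurent polynomials in $t$. Let $\mathcal F$ be the algebraic closure in $L(t)$ of the field generated over $\mathbb C$ by the individual terms $f_jt^j$ of all Laurent polynomials in $K$. Then $\mathcal F$ has transcendence degree three and is stable under $t\partial_t$ and $X$.*

*Proof.* The derivation $\delta-\xi-ct\partial_t$ preserves degrees in $t$. It therefore kills each term $f_jt^j$, and hence kills $\mathcal F$. So on $\mathcal F$ all the derivations $\delta$ and $t\partial_t$ lie in the span of $\partial_1,\partial_2,t\partial_t$. By the Jacobian criterion, $\operatorname{trdeg}\mathcal F\le3$.

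Stability under $t\partial_t$ is clear. We have $\Omega=dA\wedge dB/\{A,B\}$ and $\theta=\mathcal L_{t\partial_t}i_{t\partial_t}\Omega$. So both forms are built from elements of $\mathcal F$ and their differentials. Since $\theta\wedge\Omega\ne0$, there are $w_1,w_2,w_3\in\mathcal F$ with independent differentials. They form a transcendence basis. Hence $\theta$ and $\Omega$ have coefficients in $\mathcal F$ with respect to the $dw_i$. The linear equations defining $X$ now give $Xw_i\in\mathcal F$, and so $X\mathcal F\subset\mathcal F$. ∎

## 3. Proof of Theorem A

**Lemma 5.** *Let $f$ be a smooth real function on a ball in $\mathbb R^n$. Suppose that for each point $a$ there is a polynomial $P\ne0$ with $P(x,f(x))$ flat at $a$. Then $f$ is Nash.*

*Proof.* The polynomials $P$ with $P(x,f)$ flat at $a$ form a nonzero prime ideal $I_a$ with $I_a\cap\mathbb R[x]=0$. So $I_a=(P_a)$ with $P_a$ irreducible. Put $d(a)=\deg P_a$. The sets $\{d\le k\}$ are closed, as one sees by normalizing coefficients and passing to a limit. Irreducibility also gives:

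$(*)$ If $I_a$ is constant on a set, it is constant on its closure.

Let $\Sigma$ be the closed set of points near which $I_a$ is not constant, and suppose $\Sigma\ne\emptyset$. By Baire's theorem there is an open ball $W$ meeting $\Sigma$ such that $d$ is bounded on $W\cap\Sigma$. Each component of $W\setminus\Sigma$ has a boundary point in $W\cap\Sigma$. So $d$ is bounded on $W$ by $(*)$. Let $k$ be its maximum on $W$. It is attained on an open set $W'\subset W$.

For $a\in W'$, the elements of $I_a$ of degree at most $k$ form a line. Near a given point of $W'$, finitely many of the linear equations $\partial_x^\mu[P(x,f(x))](a)=0$ already cut out this line. So we may locally choose $P_a$ smooth in $a$, with one fixed coefficient equal to $1$. Differentiating the identities $\partial_x^\mu[P_a(x,f(x))](a)=0$, for all $\mu$, gives $\partial P_a/\partial a_i\in I_a$. By the normalization, $\partial P_a/\partial a_i=0$.

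Thus $W'\cap\Sigma=\emptyset$. By $(*)$, each component of $W'$ is closed in $W$. So $W'=W$, a contradiction.

Hence one equation $P(x,f)=0$ holds identically. A smooth submanifold of a real-analytic set of the same dimension is analytic [Mal, Ch. VI, Prop. 3.11]. Apply this to the graph of $f$. ∎

Now let $g$ be smooth, with Killing tensors $A,B$ and $C=\{A,B\}\not\equiv0$. Locally parametrize unit covectors by $t=e^{i\varphi}$ in the Riemannian case and by $t=e^\varphi$ in the Lorentzian case. On the resulting 3-manifold $S$, the fields $X$, $\partial_\varphi$ and $Y=[\partial_\varphi,X]$ form a frame and preserve $\theta\wedge\Omega$.

Let $\mathcal A$ be the smallest real algebra that contains $A,B$ and is stable under this frame. Since $C$ is nowhere flat, Proposition 4 applies to the Taylor series of $g,A,B$ at every point. Hence **at each point of $S$, any four elements of $\mathcal A$ satisfy a nontrivial polynomial relation up to a flat function.**

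Fix $s\in S$. We claim that $\mathcal A$ contains coordinates near $s$. Consider the Jacobians
$$J(f_1,f_2,f_3)=df_1\wedge df_2\wedge df_3/(\theta\wedge\Omega),\qquad f_i\in\mathcal A.$$
Their linear span is stable under the frame. If they all vanished at $s$, they would therefore all be flat there. But
$$J(A,B,\partial_\varphi A)=-C\cdot YA,\qquad J(A,B,\partial_\varphi B)=-C\cdot YB,$$
and $\partial_\varphi A\cdot YB-\partial_\varphi B\cdot YA$ is a nowhere vanishing multiple of $C$. So $C$ would be flat at $s$, which is false. This proves the claim.

Let $w_1,w_2,w_3\in\mathcal A$ be coordinates near $s$. By Lemma 5, every element of $\mathcal A$ is a Nash function of $w$. This applies to $Xw_i$, $Yw_i$ and $\partial_\varphi w_i$. So the frame $(X,Y,\partial_\varphi)$ and its dual coframe $(\theta,\theta',\theta'')$ are Nash. The pullback of $g$ to $S$ is $\theta^2\pm\theta'^2$. Restricting it to a coordinate plane through $s$ transverse to $\partial_\varphi$ gives the required chart.

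Isothermal coordinates are harmonic, hence analytic in this chart. ∎

## 4. Proof of Theorem B

### 4.1. From curves to metrics

Let $c$ be admissible. It meets the support of $N$ transversally, at smooth points of components of multiplicity two. The map $\eta\mapsto\omega(\partial_tc,\eta)\,dt$ gives an exact sequence
$$0\to T\mathbb P^1\to c^*TZ\to\Omega^1_{\mathbb P^1}(2[0]+2[\infty])\to0. \tag{3}$$
Both outer terms have degree two. So $H^1(c^*TZ)=0$, and the space of maps $\mathbb P^1\to Z$ is smooth at $c$.

The equivariant maps are the fixed locus of an involution of this space, so they too form a manifold. By (3), its tangent space is an extension of the space of forms $(a-bt^{-2})\,dt$ by $\mathbb C\,t\partial_t$. A nearby equivariant map meets $N$ at one parameter value near $0$ and one near $\infty$. By symmetry these values are $0$ and $\infty$, so the map is admissible.

Let $M$ be a slice transverse to the scalings of $t$. Then $i_{\partial_t}\Phi^*\omega=\alpha-t^{-2}\beta$ for a coframe $\alpha,\beta$ on $M$. The form $\Phi^*\omega-d(t\alpha+t^{-1}\beta)$ is closed and is killed by $i_{\partial_t}$, so it comes from $M$. It is also odd under $t\mapsto-t$, so it is zero. Thus $\Phi$ is constant along the geodesic flow of $4\alpha\beta$. This proves part 1.

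### 4.2. From metrics to curves

Take a smooth projective model $Z$ of $K$ on which $\sigma$ acts regularly. The inclusion $K\subset L(t)$ defines a morphism $\phi:\mathbb P^1_L\to Z$.

Only finitely many places map to closed points. To see this, cover $Z$ by finitely many open sets with étale coordinates $u,v$. At a place that maps to a closed point of such a set, the nonzero form $du\wedge dv=\{u,v\}\Omega$ vanishes. By Lemma 2, after finitely many equivariant blow-ups no place maps to a closed point.

Now, for each curve $E\subset Z$, the divisor $\phi^*E$ is the reduced sum of the places with centre $E$. Let $D$ be the union of the centres of $0$ and $\infty$. By Lemma 2, $\omega$ has a double pole along $D$, we have $\phi^*D=[0]+[\infty]$, and $\phi$ misses all other components of $\operatorname{div}\omega$.

The coefficients of $\phi$ are meromorphic functions. For $m$ off a proper analytic subset, it therefore specializes to equivariant maps $c_m:\mathbb P^1\to Z$ with these same properties. Each $c_m$ is an immersion: at $0,\infty$ by transversality, and elsewhere because $i_{\partial_t}\Omega\ne0$. So it is the normalization of its image $\Gamma$.

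By (3), $c_m^*TZ$ is ample, so $Z$ is rational. Let $\nu\ge0$ be the arithmetic genus of $\Gamma$ and $K_Z$ the canonical class. Adjunction gives
$$D\cdot\Gamma=2,\qquad K_Z\cdot\Gamma=-4,\qquad\Gamma^2=2+2\nu. \tag{4}$$

By the Hodge index theorem, every nonzero effective divisor disjoint from $\Gamma$ has negative square. In particular, distinct $(-1)$-curves disjoint from $\Gamma$ are disjoint from each other. Contract such curves equivariantly until none is left. Then $K_Z\cdot E\ge0$ for every curve $E$ disjoint from $\Gamma$. This has the following consequence.

$(**)$ Suppose $P-P'\sim dK_Z$ with $d\ge0$, where $P,P'$ are effective without common components and $P$ is disjoint from $\Gamma$. Then $P=0$.

Indeed, $0\le dK_Z\cdot P\le P^2$.

Applied to $\operatorname{div}\omega$, statement $(**)$ shows that $\omega$ has no zeros. So $(Z,\omega,\sigma)$ is a Poisson triple and the $c_m$ are admissible. Since $\alpha,\beta$ are independent, they locally fill the family of §4.1, and that construction returns $g$.

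The curves meeting $\Gamma$ are exactly the centres of places. So $f\in K$ is a Laurent polynomial with exponents in $[-d,d]$ if and only if
$$\operatorname{div}f+dD\ge0\quad\text{along every curve meeting }\Gamma. \tag{5}$$
Applying $(**)$ to $-\operatorname{div}f-dN$ gives $H^0(Z,dN)=\mathcal K_{2d}\oplus\mathcal K_{2d-1}$. These spaces contain two algebraically independent functions, for some $d$, exactly when $N$ is big. Such functions have nonzero bracket.

A smooth projective rational surface with big anticanonical class has a finitely generated Cox ring [TVV]. In that case $\bigoplus_d H^0(Z,dN)$ is finitely generated. Hence so is its invariant part $\bigoplus\mathcal K_{2d}$, and its anti-invariant part $\bigoplus\mathcal K_{2d-1}$ is a finite module over the invariant part. This proves part 2.

### 4.3. Normal forms

Call a 2-form *logarithmic* if, on some smooth projective model, it has only simple poles, along a normal crossing divisor. Such a form has at most a simple pole along every curve on every model. Our $\omega$ has a double pole, and in a finite field extension $\operatorname{ord}\omega+1$ is multiplied by the ramification index. So $\omega$ is not logarithmic, even after a finite extension.

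Contract $Z$ equivariantly to a minimal pair. The form $\omega$ still has no zeros. By [BB, Theorem 1.4], the minimal pair is one of the following:

- a conic bundle over $\mathbb P^1$ whose fibres are permuted by $\sigma$;
- $\mathbb P^2$ with a linear involution;
- $\mathbb P^1\times\mathbb P^1$ with the exchange of factors;
- a del Pezzo surface of degree two or one, with its Geiser or Bertini involution.

Blowing up a point of $N$ creates no zeros. In the third case, blow up a point of $N$ on the diagonal and contract the two rulings through it. This gives the second case. There the isolated fixed point lies on $N$, because $\sigma^*\omega=-\omega$, and blowing it up gives the first case.

On a conic bundle, $N$ has degree two on the fibres. There are three possibilities for its horizontal part.

**A double section.** Choose a base coordinate $x$ with $\sigma x=\pm x$, and a fibre coordinate $y$ with its pole on the section. After multiplying $y$ by a function of $x$, we have $\omega=dx\wedge dy$. Then $\sigma y=\mp y+v(x)$, and a translation of $y$ removes $v$. So the field is generated by an even $A$ and an odd $C$, which we scale so that $\{A,C\}=\frac12$. Putting $B=C^2-A^2$ gives $(\mathsf A)$.

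**Two sections.** Here $\omega=\rho\wedge dy/y$, with $\rho$ a form on the base. Up to sign, $\rho$ is the residue along a section, so it has no zeros by adjunction. Since $\omega$ is not logarithmic, $\rho$ has a double pole. So $\rho=dx$ for a base coordinate $x$. Also $\sigma y=r(x)y^{\pm1}$.

If the exponent is $+1$, then $\sigma x=-x$ after a translation. By Hilbert's Theorem 90 we may rescale $y$ to be even. Then $\omega=d(x/y)\wedge dy$, and we conclude as for a double section.

If the exponent is $-1$, then $\sigma x=x$. Rescale $y$ so that $r$ is a polynomial. Then $A=(y+\sigma y)/2$ and $B=x$ give $C=(\sigma y-y)/2$ and $C^2=A^2-r(B)$. This is $(\mathsf A)$.

**An irreducible bisection $\Sigma$.** The residue $\rho$ on the normalization of $\Sigma$ has no zeros, by adjunction. After base change to $\Sigma$ we have $\omega=\rho\wedge dy/y$. So $\rho$ has a multiple pole, $\Sigma$ is rational, and $\rho=ds$ for a coordinate $s$.

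The deck involution of $\Sigma\to\mathbb P^1$ reverses $\rho$, by the residue theorem on the fibres. We may therefore take it to be $s\mapsto-s$, with $x=s^2$ a base coordinate. The involution $\sigma$ also reverses $\rho$, and commutes with the deck involution. So the two agree on $\Sigma$.

Thus $\sigma$ acts on the generic conic over $\mathbb C(x)$ and exchanges its two points on $\Sigma$. The quotient conic has a coordinate $A$ with its pole at the image of $\Sigma$. The conic is obtained by adjoining the square root $W$ of a quadratic polynomial in $A$. The leading coefficient is $x$ times a square, since the points over $A=\infty$ generate $\mathbb C(\sqrt x)$. Completing the square and clearing denominators gives
$$W^2=x(A^2+p(x)),\qquad\omega=h(x)\,dA\wedge dx/W .$$
The residue is $\pm2h\,ds$, so $h$ is constant. Taking $B=h^2x$ gives $(\mathsf D)$.

**Del Pezzo surfaces.** Use the standard double-cover equation $W^2=F(A,B)$, with $\sigma W=-W$ and with $N$ at infinity. Then $\omega$ is a constant multiple of $dA\wedge dB/W$. The curve $N$ has a singularity worse than a node, since $\omega$ is not logarithmic.

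In degree one, $F=A^3+p(B)A+q(B)$ with $\deg p\le4$ and $\deg q\le6$. The curve $N$ is the Weierstrass cubic at $B=\infty$. It must be cuspidal, so $\deg p\le3$ and $\deg q\le5$.

In degree two, $F$ defines a smooth quartic, and its quartic part must have a triple root. We may take that part to be divisible by $B^3$. By smoothness, the coefficient of $A^3$ is nonzero. Scaling $A$ and shifting it by a linear function of $B$ gives $F=A^3+p(B)A+q(B)$, with $\deg p\le3$ and $\deg q\le4$.

In both cases a rescaling of $B$ makes $\{A,B\}=W$, which gives $(\mathsf E)$. ∎

## 5. Proof of Theorem C

**Lemma 6.** *A space of pairwise commuting Killing tensors of degree $d$ has dimension at most $d+1$.*

*Proof.* If all its elements are independent of $t$, they are constant on $\{H=1\}$. Otherwise choose an element $f_0$ and a point $s$ with $\partial_tf_0(s)\ne0$. Near $s$, every element is a function of $f_0$. It is therefore determined by its restriction to the fibre through $s$, which is a binary form of degree $d$. ∎

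For $d\ge2$ we have $d+1\le(\lfloor d/2\rfloor+1)^2$. So we may assume that $g$ is superintegrable. By Theorem A we can complexify a germ of nonconstant curvature and apply §4.2.

Fix a general curve $c=c_m$. Comparing (1) with (2) shows that the differentials of $m\mapsto c_m(0)$ and $m\mapsto c_m(\infty)$ have kernels $\ker\beta$ and $\ker\alpha$. So we may assume $c(0)\ne c(\infty)$.

**The curve $\Gamma$ is singular.** Suppose $\nu=0$. Since $H^1(\mathcal O_Z)=0$, the system $|\Gamma|$ is base-point free of dimension three. It maps $Z$ birationally onto a quadric and contracts exactly the curves disjoint from $\Gamma$. On the quadric, $2D$ is anticanonical and the class group is torsion-free. So $D$ is a hyperplane section there. By (5), $\dim(\mathcal K_0\oplus\mathcal K_1)=4$. There are thus three independent Killing vectors, and the curvature is constant. This contradiction shows that $\nu\ge1$.

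Filter $\mathcal K_d$ by the order $j\ge0$ of vanishing along $\Gamma$. Let $r_j$ be the dimension of the $j$-th graded piece. By (5), this piece embeds in one $\sigma$-eigenspace of $H^0(\mathbb P^1,c^*\mathcal O(dD-j\Gamma))$. For a bundle of degree $n\ge0$, such an eigenspace has dimension at most $\lfloor n/2\rfloor+1$. So (4) gives
$$r_j\le\max\{0,\ d+1-j(1+\nu)\}. \tag{6}$$
For $d=2k$, the sum of these bounds is at most $(2k+1)+(2k-1)+\dots+1=(k+1)^2$.

Let $d=2k+1$. It suffices to show that $r_j\le\max\{0,d-2j\}$.

**Case $\nu\ge2$.** For $j\ge1$ this follows from (6). If $r_0=d+1$, then some $f\in\mathcal K_d$ has $f\circ c=t$. Since $f$ is regular at the points of $\Gamma\setminus D$, the map $c$ is injective on $\mathbb C^*$. It is therefore an embedding, which contradicts $\nu>0$.

**Case $\nu=1$.** The immersed curve $\Gamma$ has a single node. Its preimage is invariant under $t\mapsto-t$ and is not $\{0,\infty\}$. So it is $\{t_1,-t_1\}$ with $t_1\in\mathbb C^*$, and $\sigma$ exchanges the two branches. The differential of $\sigma$ at the node is thus not $-1$, and the node lies on a curve $E$ of fixed points.

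We have $E\not\subset D$ and $E\cdot\Gamma\ge2$. Every $f\in\mathcal K_d$ is odd and is regular along $E$, so it vanishes on $E$. Replacing $dD$ by $dD-E$ lowers the quantity $d+1-j(1+\nu)$ in (6) by one, as required.

**Sharpness.** The Darboux–Koenigs Hamiltonian $H=(p_u^2+p_v^2)/(4u)$ has nonconstant curvature. It has the integrals
$$p_v,\qquad I_1=p_up_v-2vH,\qquad I_2=p_v(vp_u-up_v)-v^2H .$$
The integrals $H,p_v^2,I_1$ are independent. So the relations among $H,p_v^2,I_1,I_2$ are generated by the irreducible quadric $I_1^2+4HI_2+p_v^4=0$. Forms of degree $k$ in these four integrals therefore span a subspace of $\mathcal K_{2k}$ of dimension $(k+1)^2$. Multiplication by $p_v$ gives the same dimension in $\mathcal K_{2k+1}$. ∎

## 6. Proof of Theorem D

Let $\mathcal Q=\{x\in\mathbb C^3:x\cdot x=1\}$, with area form $\omega_0=\det(x,\cdot,\cdot)$. In any orthonormal frame put $x_\pm=x_1\pm ix_2$. Then $x_+x_-+x_3^2=1$, and $\omega_0$ is a constant multiple of $dx_+\wedge dx_3/x_+$.

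In the standard frame, define $x=\psi_\varepsilon(\gamma)$ by
$$x_+=\gamma_+,\qquad x_3=\gamma_3+\varepsilon\gamma_+^k,\qquad x_-=\gamma_--2\varepsilon\gamma_3\gamma_+^{k-1}-\varepsilon^2\gamma_+^{2k-1}. \tag{7}$$
This is an automorphism of $\mathcal Q$ that preserves $\omega_0$, with inverse $\psi_{-\varepsilon}$. It commutes with $\gamma\mapsto-\gamma$ because $k$ is odd.

### Step 1: a compact family of loops

Consider loops $\gamma(\varphi)$ in the real sphere $S^2\subset\mathcal Q$ with absolutely convergent Fourier series and $\gamma(\varphi+\pi)=-\gamma(\varphi)$. Put $t=e^{i\varphi}$. Call $\gamma$ *good* if $x=\psi_\varepsilon\circ\gamma$ has only Fourier modes $t^j$ with $j\le1$. A good loop is real and equals $\psi_{-\varepsilon}\circ x$. So it is a trigonometric polynomial of degree at most $2k-1$.

Let $G\cong SO(3)$ be the manifold of unit-speed great circles. Near a given one, use an orthonormal frame adapted to it and write
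$$\gamma_+=t\sqrt{1-h^2}\,e^{iu},\qquad\gamma_3=h.$$
Here $u,h$ are small and real, $u$ has even modes, and $h$ has odd modes.

It is enough to impose goodness on $x_+$ and $x_3$. Indeed, $x_+/t$ is then close to $1$ in the Banach algebra of series with modes $\le0$. So $1/x_+$ has modes $\le-1$, and $x_-=(1-x_3^2)/x_+$ has modes $\le1$.

Let $\Pi$ be the projection onto the odd modes $\ge3$. At $\varepsilon=0$ and $u=h=0$, the equations $\Pi x_+=\Pi x_3=0$ have linearization
$$(u,h)\mapsto(\Pi(itu),\Pi h).$$
This map is onto. Its kernel consists of constant $u$ and $h\in\langle\cos\varphi,\sin\varphi\rangle$, and is the tangent space of $G$.

Apply the analytic implicit function theorem and use the compactness of $G$. For small $\varepsilon$, the good loops near $G$ form a compact analytic 3-manifold $S$, which tends smoothly to $G$ as $\varepsilon\to0$. Translation of $\varphi$ is a free circle action on $S$, with generator $V$. The quotient $M$ is a sphere.

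### Step 2: the metric

Let $\mathrm{ev}:S\to S^2$ be the map $\gamma\mapsto\gamma(0)$. Put $\Omega=\mathrm{ev}^*\omega_0$ and $\theta'=i_V\Omega$. On a tangent vector $\dot\gamma$ to $S$, the translate of $\theta'$ by $\varphi$ takes the value
$$\omega_0(\partial_\varphi\gamma,\dot\gamma)=\omega_0(\partial_\varphi x,\dot x)=\mathrm{const}\cdot\frac{\partial_\varphi x_+\,\dot x_3-\partial_\varphi x_3\,\dot x_+}{x_+},$$
computed in an adapted frame. The right side has modes $\le1$. The left side is real and has only odd modes. So only the modes $\pm1$ occur.

Put $\theta=-\mathcal L_V\theta'$. Then $\mathcal L_V\theta=\theta'$, and therefore $\mathcal L_V(\Omega-d\theta)=0$. Translation by $\pi$ reverses both $\Omega$ and $\theta$. Hence $\Omega=d\theta$.

The forms $\theta,\theta'$ kill $V$. They are pointwise independent for $\varepsilon=0$, hence for small $\varepsilon$. So the invariant tensor $\theta^2+\theta'^2$ descends to an analytic metric $g$ on $M$, which is round for $\varepsilon=0$. The map $s\mapsto\theta_s$ identifies $S$ with the unit cotangent bundle of $g$, identifies $\theta$ with the Liouville form, and identifies $\varphi$ with the fibre angle.

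The geodesic flow is tangent to $\ker\Omega$, that is, to the fibres of the submersion $\mathrm{ev}$. So all geodesics are closed. The components $\gamma_1,\gamma_2,\gamma_3$ of $\mathrm{ev}$ are integrals. They are trigonometric polynomials in the fibre angle with only odd modes, so they are Killing tensors. They satisfy $\{\gamma_1,\gamma_2\}=\gamma_3$ on $S$.

### Step 3: all polynomial integrals

We use a classical fact [Kol]. If $j$ is the highest nonzero mode of a complex polynomial integral, then that mode is a holomorphic section of $TM^{\otimes j}$. On our sphere this bundle is $\mathcal O(2j)$. In particular, an integral with only negative modes is zero.

The components $x_1,x_2,x_3$ of $\psi_\varepsilon\circ\mathrm{ev}$ are integrals with modes $\le1$. Their first modes are linearly independent for small $\varepsilon$, so they form a basis of $H^0(\mathcal O(2))$. Products of $j$ of them span $H^0(\mathcal O(2j))$. Subtracting highest modes one at a time gives the following statement.

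*Every polynomial integral with modes $\le d$ is, on $S$, a polynomial of degree at most $d$ in $x_1,x_2,x_3$.*

Take $\varepsilon\ne0$. Inverting (7) shows that $\gamma_3$ has degree exactly $k$, and that $\gamma_1,\gamma_2$ have degree $2k-1$.

Suppose $f$ is a real integral of degree less than $k$ that is nonconstant on $S$. Then $f$ is a linear combination of the monomials
$$x_+^ax_3^b\quad(a+b<k),\qquad x_-^{a'}x_3^{b'}\quad(a'\ge1,\ a'+b'<k).$$
Since $\mathrm{ev}$ is onto, we may regard $f$ as a real polynomial function of $\gamma\in\mathcal Q$. Filter such functions by degree in $\gamma$. The associated graded ring is the domain $\mathbb C[\gamma]/(\gamma\cdot\gamma)$. By (7), the leading terms of our monomials are nonzero multiples of $\gamma_+^n$, where
$$n=a+kb\qquad\text{or}\qquad n=(2k-1)a'+kb'.$$

These exponents are all distinct. Within each family this follows by reduction modulo $k$. An equality between the two families forces $a+a'=k$, and then $b+1=2a'+b'$. This is impossible because $b<k-a=a'$.

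So the leading term of $f$ is $c\gamma_+^n$ with $c\ne0$ and $n>0$. Reality requires it to equal $\bar c\gamma_-^n$, which fails at $\gamma=(1,-i,0)$. Hence every Killing tensor of degree less than $k$ is constant on $S$, and is a multiple of a power of $H$. ∎

## 7. Proof of Theorem E

The even and odd parts of an integral of $H=|p|^2+U$ are integrals. So we use only pairs $A,B$ in which each has a definite parity and $C=\{A,B\}\not\equiv0$. The top-degree part of $C$ is a Killing tensor of $g$, so $C$ vanishes identically over no open set.

Over a small disc, the level $H=E$ is the unit bundle of the Jacobi metric $(E-U)g$. The integrals $A,B$ restrict to Killing tensors of this metric. Their bracket is nonzero for all but finitely many $E$. Theorem A, applied to two large values of $E$, shows that $g$ and $U$ are analytic.

Now let $g$ be as in the second statement, and let $U$ be nonconstant. Complexify at a point, with coordinates $z,w=x\pm iy$ and momenta $p,q$. Then $H=pq/\lambda+U$ with $\lambda\in\mathbb C(z,w)$. Let $R_d$ be the space of germs of polynomial integrals of degree at most $d$. Its dimension grows at least like $d^3$. We claim:

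(i) For each $E\in\mathbb C$, some pair has $C$ not divisible by $H-E$.

(ii) For some pair, the top-degree parts have nonzero bracket.

If (i) failed, Lemma 6 for $(E-U)g$ would give $\dim R_d-\dim R_{d-2}\le2d+1$. If (ii) failed, Lemma 6 for $g$ would give $\dim R_d-\dim R_{d-1}\le d+1$. Both contradict cubic growth.

Let $\delta$ be any derivation of $L$ that kills $\mathbb C(z,w)$. Extend it by $\delta p=\delta q=0$, and put
$$\Delta=\frac1C\det\begin{pmatrix}\delta H&\delta A&\delta B\\ \partial_pH&\partial_pA&\partial_pB\\ \partial_qH&\partial_qA&\partial_qB\end{pmatrix}\in L(p,q).$$
On the level $H=E$, take $t=p$, $\alpha=dz$ and $\beta=\lambda(E-U)\,dw$. Row reduction gives $\Delta=\pm(p/\lambda)\,\omega(\partial_t,\delta)$ on this level. Lemma 3 applies for all but finitely many $E$. Hence $\Delta$ does not depend on the pair $A,B$, and
$$\Delta=a(H)\,p+b(H)\,p^{-1},$$
where $a,b$ are rational functions over $L$.

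We show that $\Delta$ is a polynomial in $p,q$. An irreducible factor $f$ of its denominator is $p$, $q$, or $H-E$ with $E\in L\setminus\{U\}$. It divides the integral $C$, so it divides $\{H,f\}$.

- For $f=p$ or $f=q$, this says $\partial_zU=0$ or $\partial_wU=0$. That is impossible for real nonconstant $U$.
- For $f=H-E$, the bracket $\{H,f\}$ is linear in the momenta, so it must vanish. Then $E\in\mathbb C$, which is excluded by using the pair from (i).

Now use the pair from (ii), with degrees $m,n$. Killing tensors in constant curvature are polynomials in Killing vectors [Th]. So the top-degree parts of $H,A,B$ have coefficients in $\mathbb C(z,w)$ and are killed by $\delta$. By parity, $\delta$ lowers each of the three degrees by at least two. The determinant therefore has degree at most $m+n-2$, while $\deg C=m+n-1$. Hence $\Delta=0$.

Fix a general $E$, and let $\mathcal F$ be the field of Proposition 4 for $(E-U)g$. Since $\Delta=0$, we have $\xi=0$ in Lemma 3, so $\delta=ct\partial_t$ on $\mathcal F$. Thus $\delta$ kills $\mathcal F_0=\mathcal F\cap L$. As $\delta$ was arbitrary, $\mathcal F_0$ is algebraic over $\mathbb C(z,w)$.

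Choose a nonzero generator $u=f_jt^j$ of $\mathcal F$ with $j\ne0$. Every other generator $v=h_it^i$ satisfies $v^j/u^i\in\mathcal F_0$. So $\mathcal F$ is algebraic over $\mathcal F_0(u)$, and $\operatorname{trdeg}\mathcal F_0=2$. It follows that $z,w\in\mathcal F_0$. Finally, $\mathcal F$ is stable under $X$, so
$$Xz\cdot Xw=\frac1{4\lambda(E-U)}\in\mathcal F_0 .$$
Hence $U$ is algebraic over $\mathbb C(z,w)$. ∎
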